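# Continuous Sparse Fourier Transform in Any Dimension with Optimal Duration in Almost Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the recovery of a signal with $k$ off-grid frequencies in $\mathbb R^d$, separated by $\eta$ and bounded by $F$, from samples corrupted by arbitrary noise. The goal is the $\ell_2/\ell_2$ guarantee: total error proportional to the root mean square of the noise, plus $\delta$ times the norm of the signal.

In any constant dimension we achieve it with the optimal duration $T=O(1/\eta)$, using $O(k\Lambda\log^2\Lambda)$ nonadaptive samples and $k\Lambda^{O(1)}$ time, where $\Lambda\approx\log(FT/\delta)$. Earlier nearly linear time algorithms lost logarithmic factors in duration and in samples even for $d=1$. For $d\ge2$ they needed duration polynomial in $k$ to reconstruct the signal.

In general dimension, with Gaussian-weighted norms and any fixed $\gamma>0$, we obtain an absolute constant approximation factor in time $k(k/\delta)^\gamma\,\mathrm{poly}(d,\Lambda)$. The samples lie in a ball of radius $O(\sqrt{d\min\{d,\log 2kd\}}/\eta)$, which we show is optimal for $d\le k^{O(1)}$. This removes the exponential dependence on $d$ in the work of Jin, Liu and Song.

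## 1 Introduction

The frequencies of a physical signal rarely lie on a grid, and rounding them to one destroys sparsity. In the continuous Sparse Fourier Transform problem, also studied as super-resolution, we may sample

$$x(t)=x^*(t)+g(t),\qquad x^*(t)=\sum_{j\in S}v_je^{\mathbf i\langle f_j,t\rangle},\qquad |S|\le k,\tag{1}$$

at any points of a region in $\mathbb R^d$ of radius about $T$, called the *duration*. The frequencies satisfy $|f_j|\le F$ and $|f_j-f_{j'}|\ge\eta$ for $j\neq j'$, and $g$ is an arbitrary fixed function. A pair $(v_j,f_j)$ is a *tone*. Following Price and Song [PS15], we want a sum $\chi$ of at most $k$ tones with

$$\|x^*-\chi\|\le C\,(\|g\|+\delta\|v\|_2),\tag{2}$$

where $\|\cdot\|$ is a root mean square norm in time domain. We want the same bound on the total error of the individual tones. Figure 1 lists the known results in constant dimension. Throughout, $\delta\in(0,1)$ and $\Lambda=\log_2((4+FT)/\delta)$.

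| Reference | $\eta T$ for the tones | $\eta T$ for (2) | Samples | Dimension |
|---|---|---|---|---|
| [PS15] | $\log\frac k\delta$ | $\log^2k+\log\frac1\delta$ | $k\log(FT)\log\frac k\delta\log k$ | $1$ |
| [JLS23] | $\log\frac k\delta$ | $k^{1-1/d}\log\frac k\delta$ | $k(\log k)^{d+O(1)}\log\frac F\eta$ | $O(1)$ |
| This paper | $1$ | $1$ | $k\Lambda\log^2\Lambda$ | $O(1)$ |

*Figure 1: Nearly linear time algorithms for mean square noise. Factors depending only on $d$ are omitted, as is the dependence on $\delta$ in the sample bound of [JLS23]. The earlier algorithms succeed with high probability in $k$, and ours with probability $9/10$.*

Duration $\Omega(1/\eta)$ is necessary [Moi15], and about $k\log(FT/k)$ samples are needed at constant signal to noise ratio [PS15]. The algorithms of [Moi15, CM21] reach duration $O(1/\eta)$, but take time polynomial in $k$ and $F/\eta$. Price and Song point out that their sample complexity is two logarithmic factors above the presumed optimum, and that the sample-optimal discrete method of [IK14] appears hard to adapt.

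**Higher dimensions.** The algorithm of Jin, Liu and Song [JLS23] pays a factor $2^{O(d\log d)}(\log k)^d$ in samples and time. They trace this to their precise filters. They argue that the crude filters of [IK14, Kap16] fail in the continuous model, and suggest that avoiding exponential dependence on $d$ may require new methods.

Polynomial dependence on $d$ is known for noise that is bounded pointwise. Huang and Kakade [HK15] use about $k^2$ samples. Kalavasis, Kothari, Li and Zampetakis [KKLZ26] state a bound of $\tilde O(kd\log T)$ on samples and time for $T\gtrsim d^{5/2}\log k/\eta$. Their noise level is the largest noise value at a sampled point. They bound the error of each tone separately, with a factor $d^3$ in the frequency error. Such bounds do not yield (2).

**Our results.** One algorithm addresses the questions raised in both [PS15] and [JLS23].

- In constant dimension it achieves the last row of Figure 1 (Corollary 3.5). For $\delta\ge(FT)^{-O(1)}$ and $k\le(FT)^{1-\Omega(1)}$, the number of samples is within $O((\log\log FT)^2)$ of optimal.
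- In any dimension it runs in time $k(k/\delta)^\gamma\mathrm{poly}(d,\Lambda)$ with $T=O_\gamma(\sqrt{d\min\{d,\log2kd\}}/\eta)$ (Corollary 3.6). It achieves (2) with an absolute constant $C$ in a Gaussian-weighted norm. For the uniform norm on a cube, used in [JLS23], we get $C=\mathrm{poly}(d)$ with a further factor $O(d)$ in duration.
- For $d\le k^{O(1)}$, no algorithm using $\mathrm{poly}(k)$ samples can improve this radius by more than a constant factor, even for pointwise bounded noise (Theorem 3.7).

In high dimension our runtime is larger than the one stated in [KKLZ26]. The gains over that work are in duration, noise model and error.

**Techniques of [Kap16].** Kapralov's discrete algorithm hashes frequencies into buckets with a crude filter, whose cost in samples involves no factor of the form $\log^d$. The filter leaks, so the residual must be reduced over many rounds. The expensive measurements, which locate frequencies, are taken once and reused in every round. This is sound because the total leakage into the buckets of isolated frequencies is bounded by an $\ell_1$ norm, even if the residual depends on the hash functions. False positives and frequencies that are not isolated are controlled by cheaper procedures with fresh samples. A last phase turns the $\ell_1$ bound into an $\ell_2$ bound.

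**Our techniques.** We carry this plan off the grid. Three obstacles arise.

First, as [JLS23] observe, noise near a true frequency stays in its bucket under every hashing. We therefore bound only the sum of the noise over the buckets of all tones. With Gaussian sample points this sum is essentially at most $\|g\|^2$, in every dimension (Lemma 5.3).

Second, an off-grid tone can never be subtracted exactly. We treat what remains of it as a false positive. Every round re-estimates all amplitudes and frequencies, using measurements whose number does not depend on $F$. This keeps the false positives much smaller than the previous residual, which is what reuse requires.

Third, a $d$-dimensional filter costs $2^{\Omega(d)}$. We sample on random lattices of rank $m$, where $m$ is a free parameter, and pay $2^{O(m)}$. For large $d$, taking $m$ to be a small multiple of $\log k$, plus $\log 2d$, already gives the optimal duration.

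We also use several standard tools:

- the merge, estimate and prune loop of [NT09];
- location by shrinking a region [HIKP12, PS15];
- $\ell_1$ regression with outliers [CT05, DMT07];
- reading a frequency offset from a time-weighted measurement [AF95].

Gaussian sample points appear in [HK15].

**Related work.** An earlier continuous algorithm, with a more restrictive noise model, is [BCGLS12]. The radius $\sqrt{d\log k}/\eta$ appears in [QGRDZ22], with runtime exponential in $d$. Recovery without a frequency gap [CKPS16, CCSW26] and the discrete transform in high dimension [CL26] are different problems, which we do not address.

## 2 Preliminaries

We write $e_f(t)=e^{\mathbf i\langle f,t\rangle}$ and use $|\cdot|$ for the Euclidean norm. A set is *$R$-separated* if its pairwise distances are at least $R$. Real arithmetic, rounding, elementary functions and Gaussian sampling have unit cost.

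The signal is available for $|t|\le T$, and we set $g=0$ outside this ball. For a width $\sigma$, define

$$\|h\|_\sigma^2=\sup_{1\le s\le2}\ \mathbf E_{t\sim N(0,s\sigma^2I)}|h(t)|^2,\qquad \mu=\|g\|_\sigma+\delta\|v\|_2 .$$

In particular $\|g\|_\sigma\le\sup|g|$. The algorithm does not need to know $\mu$.

For a list of tones $\chi=\{(w_l,c_l)\}$, let $\mathrm{Err}(\chi)^2$ be the least cost of a partial matching between $\chi$ and the true tones. A matched pair costs $(|w_l-v_j|+\sigma|v_j||c_l-f_j|)^2$. An unmatched tone on either side costs its squared magnitude.

**Parameters.** Fix an integer $m$ with $\log_2(2d)\le m\le2d$. Let $\Gamma=1$ if $m=2d$, and $\Gamma=k^{1/m}$ otherwise. For a large absolute constant $C_1$, set

$$\varepsilon=2^{-C_1m},\qquad \sigma=\frac{T}{20\sqrt{C_1d}},\qquad \rho=10\sqrt{C_1m},\qquad \Delta=2^{C_1}\Gamma\sqrt m .$$

In the algorithm and its analysis we rescale time so that $\sigma=1$, and write $\|h\|$ for $\|h\|_1$ in the above sense. We assume that $\eta\ge10\Gamma\Delta$ after rescaling.

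We write $X\lesssim Y$ for $X\le O(1)Y$, and $X\preceq Y$ for $X\le(2^mT)^{O(1)}Y$. In both cases the constants are absolute and independent of $C_1$. Since $d\le2^m$, we can take $C_1$ so large that each of the finitely many factors hidden by $\preceq$ is at most $\lambda:=\varepsilon^{-1/100}$, and that $\Delta\ge3\Gamma(\rho+2)$. Constants in bounds on samples and time may depend on $C_1$.

**Lemma 2.1.** *Let $P$ be $\Delta$-separated with $|P|\le k$, and let $y\in\mathbb R^d$. At most one point of $P$ is at distance less than $\Delta/3$ from $y$. The $i$-th closest of the others is at distance at least $R_i:=\Delta i^{1/d}/5$. Moreover, $\sum_{i\le k}(\sqrt m/R_i)^m\preceq\varepsilon$.*

**Hashing.** For an integer *capacity* $1\le k'\le k$, let $b$ be the least power of two with $b^m\ge k'/\varepsilon$, and let $\alpha=1/(b\sqrt m)$. For $u\in\mathbb Z^m$ and $\theta$ in the torus $[-\pi,\pi)^m$, define

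$$G(u)=\prod_{i=1}^m\frac{(b-|u_i|)_+}{b^2},\qquad K(\theta)=\sum_uG(u)e^{\mathbf i\langle\theta,u\rangle},\qquad \Psi(\theta)=\prod_{i=1}^m(1+b|\theta_i|)^{-2}.$$

The filter $G$ is a probability distribution with $G\le b^{-m}$, and $\alpha|u|\le1$ on its support. The *buckets* are the $(4b)^m$ points $\beta$ of the torus whose coordinates are multiples of $2\pi/(4b)$. A matrix $A\in\mathbb R^{d\times m}$ with independent $N(0,\alpha^2)$ entries hashes a frequency $f$ to $A^{\mathsf T}f\bmod2\pi$.

**Lemma 2.2.**

1. *$0\le K\le1$, and $K(\theta-\beta)\ge2^{-m}$ for the bucket $\beta$ nearest to $\theta$. Also $\sum_\beta K(\theta-\beta)=4^m$.*
2. *$K\preceq\Psi$ and $|\nabla K|\preceq b\Psi$.*
3. *If $\|\theta-\theta'\|_\infty\le\pi/b$, then $\Psi(\theta)\preceq\Psi(\theta')$. If points $\theta_j$ have distinct nearest buckets, then $\sum_j\Psi(\theta-\theta_j)^{3/4}\preceq1$ for all $\theta$.*
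4. *$\mathbf E_A\Psi(A^{\mathsf T}\xi)\preceq b^{-m}+(\sqrt m/|\xi|)^m$.*

For a *shift* $t\sim N(0,I)$ independent of $A$, the *measurement* of a function $h$ is

$$W_\theta(h;t)=\sum_uG(u)\,h(t+Au)\,e^{-\mathbf i\langle\theta,u\rangle}.$$

The point $t+Au$ has distribution $N(0,s(u)I)$, where $s(u)=1+\alpha^2|u|^2\in[1,2]$.

Call $A$ *legal* if its operator norm is at most $\alpha T/2$, and call $t$ *legal* if $|t|\le T/2$. If both are legal, all sample points lie in the ball. Otherwise the algorithm takes no samples and uses the value $0$. A standard Gaussian $d\times m$ matrix has norm above $\sqrt d+\sqrt m+y$ with probability at most $e^{-y^2/2}$ [DS01]. Hence $(A,t)$ is illegal with probability at most $\varepsilon^2$.

We have $W_\theta(e_f;t)=e_f(t)K(A^{\mathsf T}f-\theta)$. So for legal $(A,t)$, Lemma 2.2 gives

$$|W_\theta(e_f;t)|+|\nabla_fW_\theta(e_f;t)|\preceq\Psi(A^{\mathsf T}f-\theta).\tag{3}$$

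**The residual.** A *model* is a sum $\chi=\sum_lw_le_{c_l}$ of at most $k$ tones with $\Delta$-separated frequencies. Tone $l$ *matches* $j\in S$ if $|c_l-f_j|\le1/2$. Its *remainder* $y_l$ and *distortion* $a_l$ are

$$y_l=v_je_{f_j}-w_le_{c_l},\qquad a_l=|w_l-v_j|+|v_j||c_l-f_j|$$

if it matches $j$. If it matches nothing, they are $y_l=-w_le_{c_l}$ and $a_l=|w_l|$. Let $M\subseteq S$ be the set of *missed* tones, those that nothing matches. Then

$$x^*-\chi=\sum_{j\in M}v_je_{f_j}+\sum_ly_l .$$

For $p\in\{1,2\}$, let $M_p=\|v_M\|_p$ and $D_p=\|a\|_p$. Note that $\mathrm{Err}(\chi)\le M_2+D_2$.

Let $\varphi$ be a $C^1$ vector-valued function of the frequency. Extend it linearly to sums of tones by $\varphi(ve_f)=v\varphi(f)$. Integrating along the segment from $c_l$ to $f_j$ gives

$$|\varphi(y_l)|\le2a_l\int(|\varphi|+|\nabla\varphi|)\,d\nu_l .\tag{4}$$

Here $\nu_l$ is the average of the point mass at $c_l$ and the uniform distribution on that segment. For an unmatched tone it is the point mass.

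**Lemma 2.3.** *For $J\subseteq S$ and $s\in[1,2]$,*

$$\Big|\,\mathbf E_{t\sim N(0,sI)}\big|\textstyle\sum_{j\in J}v_je_{f_j}(t)\big|^2-\|v_J\|_2^2\,\Big|\preceq\varepsilon\|v_J\|_2^2 .$$

*Every model satisfies $\|\sum_ly_l\|\lesssim D_2$, and hence $\|x^*-\chi\|\lesssim M_2+D_2$.*

The three lemmas are proved in Appendix A.

## 3 The algorithm and proof overview

The algorithm maintains a model. In each round it locates missed tones in the residual, and then builds a new model from the old and new frequencies.

**Measuring $x$.** Let $F'$ be the least power of two that is at least $\max\{F,1\}$. Let $n=\lceil C(d+\log(\varepsilon^{-1}\log_22F'))\rceil$ for a large constant $C$, and let $\zeta=2^{-13}$.

A *hashing* $H$ consists of a matrix $A$ and, for each scale $R=F',F'/2,\dots,1$, a list of $n$ independent pairs of shifts $(t_i,t_i')$. The difference of a pair is $\tau_i=t_i'-t_i=z_i/(64R)$ with $z_i\sim N(0,I)$. Its midpoint is an independent $N(0,(1-(128R)^{-2})I)$ vector. Thus each shift is standard Gaussian.

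> **Algorithm 1: Locate$(\chi,H)$.** For every bucket $\beta$:
> 1. Set $\hat f=0$, and write $W(t)=W_\beta(x-\chi;t)$.
> 2. For $R=F',F'/2,\dots,1$, using the pairs of scale $R$:
>    - set $\phi_i=\arg\big(W(t_i')\overline{W(t_i)}e^{-\mathbf i\langle\hat f,\tau_i\rangle}\big)\in(-\pi,\pi]$, with $\arg0=0$;
>    - find $h$ minimizing $\sum_i|\phi_i-\langle h,\tau_i\rangle|$ up to an additive $8\zeta n$, and add $h$ to $\hat f$.
> 3. Add $\hat f$ to the output list.

A list *locates* $j$ if it contains a point within $1/2$ of $f_j$. Given a model and a list, $U_p$ denotes the $\ell_p$ norm of the amplitudes of the missed tones that are not located.

Let $I=2\lceil\log_2(2/\delta)\rceil$. At the start we draw $r_{\max}=\Theta(\log(I/\varepsilon))$ *stored* hashings of capacity $k$. The following theorem holds for all models at once, so the stored samples can be used in every round.

**Theorem 3.1.** *With probability at least $0.99$ over the stored hashings, the following holds for every model $\chi$. The union of the lists Locate$(\chi,H)$ over the stored $H$ satisfies*

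$$U_1\le\lambda\big(\varepsilon^{1/8}M_1+D_1+\sqrt k\,\mu\big)+\varepsilon\sqrt{k/I}\,M_2 .$$

The last term comes from tones that most stored hashings fail to handle. To control it, each round also uses one fresh hashing, usually of small capacity.

**Lemma 3.2.** *Fix a model $\chi$ and a real number $0<k'\le k$. Run Locate with a fresh hashing of capacity $\lfloor k'\rfloor$, or return the empty list if $k'<1$. Then*

$$\mathbf E\,U_2\le\lambda\sqrt\varepsilon M_2+O\big(D_2+\mu+\mathbf 1_{k'<k}\,M_1/\sqrt{k'}\big).$$

**Reducing distortion.** The subroutine Thin$(L,R)$ scans a list $L$ in order and returns an $R$-separated sublist. Every dropped point is within $\Gamma R$ of an earlier point that was kept. It is implemented in Section 9.1.

For a fresh pair $(A,t)$ of capacity $k$ and a candidate frequency $c$, define the vector

$$Z_c(h)=\mathbf 1_{\rm legal}\cdot e_{-c}(t)\,W_{A^{\mathsf T}c}(h;t)\cdot(1,-\mathbf it)\in\mathbb C^{1+d}.$$

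If the indicator is omitted, the expectation of $Z_c(e_{c+\xi})$ is

$$\kappa(\xi)\,(1,\xi),\qquad\text{where}\quad\kappa(\xi)=\sum_uG(u)e^{-s(u)|\xi|^2/2}\in[e^{-|\xi|^2},e^{-|\xi|^2/2}].\tag{5}$$

So the mean of $Z_c$ reveals both the amplitude and the frequency of a tone near $c$. Let $\vartheta$ be a $C^1$ piecewise cubic function of $|\xi|$, with values in $[0,1]$ and slope at most $2$ in magnitude, equal to $1$ for $|\xi|\le\rho$ and to $0$ for $|\xi|\ge\rho+1$. Put $\mathcal K(\xi)=\vartheta(\xi)\kappa(\xi)(1,\xi)$.

Our lists have length at most $L_{\max}=k+(r_{\max}+1)(4b)^m$, with $b$ taken at capacity $k$. Let $q=(1+4\Gamma\Delta)^d+L_{\max}/k$ and $r=6+2\lceil\log_2q\rceil$.

> **Algorithm 2: Reestimate$(\chi,L)$.**
> 1. Replace $L$ by Thin$(L,1/(2\Gamma))$.
> 2. Repeat $r$ times: draw $\lceil\varepsilon^{-2}\rceil$ fresh pairs $(A,t)$, let $\bar Z_c$ be the average of $Z_c$ over them, and for every $c\in L$ form the vector $\bar Z_c(x-\chi)+\sum_lw_l\mathcal K(c_l-c)$.
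> 3. For each $c$, among its $r$ vectors choose the one that is the center of the smallest ball containing more than half of them. Call it $Y_c=(Y^0,Y^1)\in\mathbb C\times\mathbb C^d$.
> 4. If $Y^0\ne0$ and $|Y^1|\le2|Y^0|$, let $\xi'=\mathrm{Re}(Y^1/Y^0)$ and *propose* the tone $(Y^0/\kappa(\xi'),\,c+\xi')$.
> 5. Sort the proposals by decreasing magnitude, apply Thin$(\cdot,2\Delta)$ to their frequencies, and return the first $k$ that remain (or all, if fewer remain).

**Lemma 3.3.** *Fix a model $\chi$ and a list $L$ of length at most $L_{\max}$ that contains the frequencies of $\chi$. Then Reestimate$(\chi,L)$ returns a model. For $p\in\{1,2\}$, its parameters $M_p'$ and $D_p'$ satisfy*

$$\max\{\mathbf E D_p',\ \mathbf EM_p'-U_p\}\le\lambda\varepsilon(M_p+D_p)+O(k^{1/p-1/2}\mu).$$

**The main loop.** The fresh hashings grow geometrically toward the end of the run. This converts the $\ell_1$ bound into an $\ell_2$ bound, while keeping their total capacity $O(k)$.

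> **Algorithm 3: ContinuousSFT.**
> 1. Draw the stored hashings and take their samples. Set $\chi=0$.
> 2. For $i=0,\dots,I+11$:
>    - set $k_i=k\min\{1,\max\{1/I,2^{i-I}\}\}$;
>    - let $L$ consist of the frequencies of $\chi$, the outputs of Locate on the stored hashings, and, if $k_i\ge1$, its output on a fresh hashing of capacity $\lfloor k_i\rfloor$;
>    - replace $\chi$ by Reestimate$(\chi,L)$.
> 3. Return $\chi$.

We state the final results in the original units.

**Theorem 3.4.** *There is an absolute constant $C$ with the following property. Let $\log_2(2d)\le m\le2d$ and $T\ge C\Gamma^2\sqrt{dm}/\eta$. For every signal (1), with probability at least $9/10$, ContinuousSFT returns at most $k$ tones with*

$$\mathrm{Err}(\chi)+\|x^*-\chi\|_\sigma\le C(\|g\|_\sigma+\delta\|v\|_2),\qquad\sigma=\Theta(T/\sqrt d).\tag{6}$$

*It takes $2^{O(m)}\log(2\Gamma)\,k\Lambda\log^2\Lambda$ nonadaptive samples in the ball $|t|\le T$. Its runtime is*

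$$2^{O(m)}\Big(1+\frac{\ln(k/\delta)}m\Big)^m\,k\,(\Lambda+\log k)^{O(1)}.$$

For a cube $Q$, let $\|h\|_Q$ denote the root mean square of $h$ under the uniform distribution on $Q$.

**Corollary 3.5.** *Let $d$ be constant and $Q=[-T,T]^d$ with $T\ge C_d/\eta$. With probability $9/10$ one can achieve*

$$\mathrm{Err}(\chi)+\|x^*-\chi\|_Q\le C_d(\|g\|_Q+\delta\|v\|_2)$$

*using $O(k\Lambda\log^2\Lambda)$ samples in $Q$ and $k\Lambda^{O(1)}$ time.*

**Corollary 3.6.** *Fix $\gamma\in(0,1)$. For every $d$, guarantee (6) can be achieved whenever*

$$T\ge C_\gamma\sqrt{d\min\{d,\log2kd\}}/\eta,$$

*using $k^{1+\gamma}\mathrm{poly}(d)\Lambda\log^2\Lambda$ samples and $k(k/\delta)^\gamma\mathrm{poly}(d,\Lambda)$ time. The polynomials depend on $\gamma$. On a cube $Q$ of side $4dT$, the same resources give $\|x^*-\chi\|_Q\le O(d^{5/2})(\|g\|_Q+\delta\|v\|_2)$ with probability $4/5$.*

**Theorem 3.7.** *For every $C\ge1$ there is $c>0$ such that the following holds for all $d\ge1$, $k\ge4$ and $F\ge4\eta$. If $T\le c\sqrt{d\min\{d,\log k\}}/\eta$, then no algorithm taking $k^C$ samples in $|t|\le T$, even adaptively, achieves $\mathrm{Err}(\chi)\le C\sup|g|+\|v\|_2/2$ with probability $9/10$ on every signal (1).*

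## 4 Organization

Section 5 treats location in a single bucket and bounds the total noise in the buckets. Section 6 proves Theorem 3.1 and Lemma 3.2. Section 7 proves Lemma 3.3, Theorem 3.4 and the corollaries. Section 8 proves the lower bound. The error analysis in Sections 5–7 assumes exact transforms and successful neighbor searches. Section 9 implements both and accounts for their errors.

## 5 Analysis of Locate: basic claims

### 5.1 Location in one bucket

A scale is *balanced* if every unit vector $y$ satisfies $\sum_i|\langle y,z_i\rangle|\ge n/2$ and $\sum_i\langle y,z_i\rangle^2\le4n$. The next claim follows from standard concentration bounds (see Appendix A).

**Claim 5.1.** *Fix a set $E\subseteq\mathbb R^d$ of standard Gaussian measure at most $2^{-12}$. With probability at least $1-\varepsilon$, every scale is balanced and has at most $n/512$ pairs with a shift in $E$.*

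**Lemma 5.2.** *Fix a bucket, a number $a\ne0$ and a frequency $f$ with $|f|\le F$. Call a shift $t$ clean if the value $W(t)$ used by Locate satisfies $|W(t)-ae_f(t)|\le\zeta|a|$. Suppose every scale is balanced, and in all but $n/512$ of its pairs both shifts are clean. Then the output for this bucket is within $1/2$ of $f$.*

*Proof.* We show that scale $R$ reduces the error from at most $R$ to at most $R/2$. Let $h^*=f-\hat f$, with $|h^*|\le R$. By balance, at most $4n/64^2=n/1024$ pairs have $|\langle h^*,\tau_i\rangle|>1$. Hence $|\phi_i-\langle h^*,\tau_i\rangle|\le4\zeta$ outside a set $B$ of at most $n/256$ pairs.

Let $y=h-h^*$. By Cauchy–Schwarz, $\sum_{i\in B}|\langle y,z_i\rangle|\le n|y|/8$. Comparing the objective at $h$ and at $h^*$ gives

$$8\zeta n\ \ge\ \sum_{i\notin B}\big(|\langle y,\tau_i\rangle|-8\zeta\big)-\sum_{i\in B}|\langle y,\tau_i\rangle|\ \ge\ \frac{n|y|}{4\cdot64R}-8\zeta n .$$

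Thus $|y|\le2^{12}\zeta R=R/2$. ∎

### 5.2 Total noise in the buckets

Summing over the buckets cancels all nonconstant characters that appear below, since their coordinates are less than $4b$ in magnitude. Therefore

$$\sum_\beta K(\theta-\beta)|W_\beta(h;t)|^2=(4b)^m\sum_{u,u'}G(u)G(u')G(u-u')\,h(t+Au)\overline{h(t+Au')}\,e^{-\mathbf i\langle\theta,u-u'\rangle}.$$

The same computation shows that $\Omega:=\sum_\beta K(\theta-\beta)^3$ equals $(4b)^m\sum_{u,u'} G(u)G(u')G(u-u')$ for every $\theta$. By Lemma 2.2, $8^{-m}\le\Omega\le4^m$. Define two positive semidefinite quadratic forms:

$$Q^0_c(h)=\mathbf E_{A,t}|W_{A^{\mathsf T}c}(h;t)|^2,\qquad Q^1_c(h)=\frac1\Omega\,\mathbf E_{A,t}\sum_\beta K(A^{\mathsf T}c-\beta)|W_\beta(h;t)|^2 .$$

Each of them can be written as

$$Q_c(h)=\sum_{u,u'}\pi(u,u')\,\mathbf E\big[(he_{-c})(t+Au)\,\overline{(he_{-c})(t+Au')}\big]\tag{7}$$

for a symmetric probability distribution $\pi$ with $\pi(u,u')\le32^mG(u)G(u')$.

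**Lemma 5.3.** *Let $P$ be $\Delta$-separated, with $|P|$ at most the capacity. For either form and every $h$,*

$$\sum_{c\in P}Q_c(h)\le(1+\varepsilon')\|h\|^2,\qquad\text{where }\varepsilon'\preceq\varepsilon.$$

*Proof.* Fix $u,u'$, and put $X=t+Au$ and $X'=t+Au'$. Corresponding coordinates of $X$ and $X'$ have correlation

$$\varrho=\frac{1+\alpha^2\langle u,u'\rangle}{\sqrt{s(u)s(u')}}\in[0,1].$$

Expanding the square gives $1-\varrho^2\ge\alpha^2|u-u'|^2/4$. We can realize the pair as

$$X=\sqrt{s(u)}\,(\sqrt\varrho\,Y+\sqrt{1-\varrho}\,Y'),\qquad X'=\sqrt{s(u')}\,(\sqrt\varrho\,Y+\sqrt{1-\varrho}\,Y''),$$

with independent standard Gaussian vectors $Y,Y',Y''$. Define $V_c:L^2(X)\to L^2(Y)$ by $V_ch=\mathbf E[(he_{-c})(X)\mid Y]$, and define $V_c'$ in the same way from $X'$. The expectation in (7) equals $\langle V_ch,V'_ch\rangle$.

We show that the operators $V_c$ are almost orthogonal, in the style of Cotlar and Stein. Let $Y_1,Y_2$ be conditionally independent copies of $Y$ given $X$. Then

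$$\langle V_cV_{c'}^*\varphi,\psi\rangle=\mathbf E\big[e_{c'-c}(X)\varphi(Y_1)\overline{\psi(Y_2)}\big].$$

Given $Y_1$ and $Y_2$, the vector $X$ is Gaussian with covariance $s(u)\frac{1-\varrho}{1+\varrho}I$. Taking the expectation over $X$ first, we obtain

$$\|V_cV_{c'}^*\|\le\exp\Big(-\frac{1-\varrho}{2(1+\varrho)}|c-c'|^2\Big)\le\exp\big(-\alpha^2|u-u'|^2|c-c'|^2/32\big).$$

By the Schur test and Lemma 2.1, the block operator $(V_cV_{c'}^*)_{c,c'\in P}$ has norm at most

$$B(u,u')=1+\sum_{1\le i<|P|}\exp\big(-\alpha^2|u-u'|^2R_i^2/32\big).$$

Hence $\sum_c\|V_ch\|_{L^2(Y)}^2\le B(u,u')\|h\|^2$, and the same holds for $V'_c$. By Cauchy–Schwarz, $\sum_c|\langle V_ch,V_c'h\rangle|\le B(u,u')\|h\|^2$.

It remains to average over $\pi$. Since $G\le b^{-m}$, for every $u'$ we have

$$\sum_uG(u)e^{-\alpha^2|u-u'|^2R_i^2/32}\le\Big(\frac1b\sum_{z\in\mathbb Z}e^{-\alpha^2R_i^2z^2/32}\Big)^m\le\Big(\frac1b+\frac{11\sqrt m}{R_i}\Big)^m .$$

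So $\mathbf E_\pi B-1\preceq|P|b^{-m}+\sum_{i\le k}(\sqrt m/R_i)^m\preceq\varepsilon$. ∎

## 6 Analysis of Locate: bounding the tones that are not located

### 6.1 Stored hashings

**Proof of Theorem 3.1.** Let $\mu_j^2=Q^1_{f_j}(g)$. Lemma 5.3 gives $\sum_j\mu_j\lesssim\sqrt k\,\mu$. For a hashing $H$, put $\theta_j=A^{\mathsf T}f_j$, and let $\beta_j$ be the nearest bucket. Say that $j$ is *well hashed* by $H$ if:

1. $A$ is legal and every scale is balanced;
2. $\sum_{j'\in S\setminus\{j\}}\Psi(\theta_{j'}-\theta_j)\le\sqrt\varepsilon$;
3. at every scale, in all but $n/512$ pairs both shifts are legal and satisfy $|W_{\beta_j}(g;t)|^2\le2^{20}8^m\mu_j^2$.

These conditions do not involve $\chi$.

*Most tones are usually well hashed.* By Lemmas 2.1 and 2.2, the sum in condition 2 has expectation $\preceq\varepsilon$. So condition 2 fails with probability $\preceq\sqrt\varepsilon$.

Next, $\mathbf E|W_{\beta_j}(g;t)|^2\le2^m\Omega\mu_j^2\le8^m\mu_j^2$. With probability at least $15/16$ over $A$, the expectation over $t$ is therefore at most $16\cdot8^m\mu_j^2$. For such $A$, the shifts that violate condition 3 have measure at most $2^{-16}+\varepsilon^2\le2^{-12}$, and Claim 5.1 applies. Altogether, $j$ is well hashed with probability at least $3/4$.

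Let $S^*$ be the set of tones that are well hashed by fewer than half of the stored hashings. By the Chernoff bound and the choice of $r_{\max}$, each tone lies in $S^*$ with probability at most $\varepsilon^2/(100I)$. Hence $|S^*|\le\varepsilon^2k/I$ with probability at least $0.99$. We assume this event. The rest of the proof is deterministic.

*Bounding leakage.* Fix any model $\chi$ and a stored $H$. Let $J$ be the set of missed tones that are well hashed by $H$. For $j\in J$, define

$$\ell_j=\sum_{j'\in M\setminus\{j\}}|v_{j'}|\Psi(\theta_{j'}-\theta_j)+\sum_la_l\int\Psi(A^{\mathsf T}f-\theta_j)\,d\nu_l(f).$$

By (3), (4) and Lemma 2.2, every shift satisfying condition 3 has

$$|W_{\beta_j}(x-\chi;t)-v_jK(\theta_j-\beta_j)e_{f_j}(t)|\preceq\ell_j+\mu_j .$$

Since $K(\theta_j-\beta_j)\ge2^{-m}$, Lemma 5.2 shows that $j$ is located unless $|v_j|\preceq\ell_j+\mu_j$.

Two points with the same nearest bucket have $\Psi(\theta_j-\theta_{j'})\ge2^{-O(m)}>\sqrt\varepsilon$. So the tones of $J$ have distinct nearest buckets, and $\sum_{j\in J}\Psi(\theta-\theta_j)\preceq1$ for *every* $\theta$. Thus the second part of $\ell_j$ sums over $J$ to $\preceq D_1$, wherever the frequencies of $\chi$ lie.

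For the first part, fix $j'\in M$. By condition 2 for each $j\in J$,

$$\sum_{j\in J\setminus\{j'\}}\Psi(\theta_{j'}-\theta_j)\le\varepsilon^{1/8}\sum_{j\in J}\Psi(\theta_{j'}-\theta_j)^{3/4}\preceq\varepsilon^{1/8}.$$

Hence the tones of $J$ that are not located have $\ell_1$ norm $\preceq\varepsilon^{1/8}M_1+D_1+\sqrt k\mu$.

*Putting it together.* Average this bound over the stored hashings. Every tone of $M\setminus S^*$ that is not located is counted in at least half of them. The remaining tones contribute at most $\sqrt{|S^*|}\,M_2\le\varepsilon\sqrt{k/I}\,M_2$. ∎

### 6.2 A fresh hashing

Using the nearest bucket, as above, amplifies the noise by $2^{O(m)}$. To keep the approximation factor constant, we now analyze a randomly chosen bucket. The algorithm tries all buckets, so this choice appears only in the proof.

**Proof of Lemma 3.2.** Let $J$ consist of the $\lfloor k'\rfloor$ largest missed tones, or all of them if there are fewer. Every other missed tone has magnitude at most $M_1/k'$, so

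$$\|v_{M\setminus J}\|_2\le\mathbf 1_{k'<k}M_1/\sqrt{k'}.\tag{8}$$

This settles the case $k'<1$. Otherwise write $h=x^*-\chi+g=h_1+h_2$, where $h_1=\sum_{j\in J}v_je_{f_j}$. By Lemma 2.3, $\|h_2\|\lesssim\|v_{M\setminus J}\|_2+D_2+\mu$.

Fix $j\in J$ with $v_j\neq0$, and put $\theta_j=A^{\mathsf T}f_j$. Given $A$, and independently of the shifts, choose a bucket $\beta$ with probability $K(\theta_j-\beta)^3/\Omega$. Let

$$X_j=\frac{\mathbf E_t|W_\beta(h-v_je_{f_j};t)|^2}{K(\theta_j-\beta)^2},\qquad\text{so that}\qquad\mathbf EX_j\le Q^1_{f_j}(h-v_je_{f_j}).$$

Suppose that $A$ is legal and $X_j\le2^{-13}\zeta^2|v_j|^2$. Then all shifts outside a set of measure $2^{-12}$ are legal and clean for $a=v_jK(\theta_j-\beta)$. By Claim 5.1 and Lemma 5.2, $j$ is then located with probability at least $1-\varepsilon$. Markov's inequality for $X_j$ gives

$$|v_j|^2\Pr[j\text{ is not located}]\lesssim\varepsilon|v_j|^2+Q^1_{f_j}(h_1-v_je_{f_j})+Q^1_{f_j}(h_2).$$

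By Lemma 5.3, the last term sums over $J$ to at most $2\|h_2\|^2$. For the middle term, expanding (7) gives

$$\sum_{j\in J}Q^1_{f_j}(h_1-v_je_{f_j})=\sum_{j\in J}Q^1_{f_j}(h_1)-2\sum_{u,u'}\pi(u,u')\,\mathbf E|h_1(t+Au)|^2+\|v_J\|_2^2 .$$

By Lemmas 5.3 and 2.3, the first sum on the right is at most $(1+\varepsilon')\|v_J\|_2^2$ and the second is at least $(1-\varepsilon')\|v_J\|_2^2$, for some $\varepsilon'\preceq\varepsilon$. The total is at most $3\varepsilon'M_2^2$. Adding the tones in (8) and applying Jensen's inequality proves the lemma. ∎

## 7 Analysis of Reestimate and ContinuousSFT

### 7.1 Analysis of Reestimate

Let $L$ be the list after step 1. For $c\in L$, define

$$Y_c^*=\sum_{j\in S}v_j\mathcal K(f_j-c),\qquad E_c=|Y_c-Y_c^*|.$$

At most one term of $Y_c^*$ is nonzero. Call $P\subseteq L$ *admissible* if it is $\Delta$-separated and $|P|\le k$. Let $\mathcal E_p$ be the maximum of $\|(E_c)_{c\in P}\|_p$ over admissible $P$. Lemma 3.3 follows at once from the next two lemmas.

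**Lemma 7.1.** *$\mathbf E\,\mathcal E_p\lesssim\varepsilon'(M_p+D_p)+k^{1/p-1/2}\mu$, where $\varepsilon'\preceq\varepsilon$.*

*Proof.* Consider one repetition of step 2, and put $\varphi_c(f)=\bar Z_c(e_f)-\mathcal K(f-c)$. The vector formed for $c$ differs from $Y_c^*$ by $\bar Z_c(g)+\varphi_c(x^*-\chi)$. Let $\omega_c$ be the expected norm of this difference.

*The tones.* We claim that

$$\mathbf E\big(|\varphi_c(f)|+|\nabla\varphi_c(f)|\big)\preceq\begin{cases}\varepsilon&\text{for all }f,\\ b^{-m}+(\sqrt m/|f-c|)^m&\text{if }|f-c|\ge\rho+1.\end{cases}$$

The second bound follows from (3) and Lemma 2.2(4), since $\mathcal K$ and its gradient vanish in that range. For the first, there are three contributions.

- $Z_c(e_f)$ and its gradient are $\preceq1$ by (3). So their averages deviate from their means by $\preceq\varepsilon$ in expectation.
- Without the indicator, their second moments are still $\preceq1$. By Cauchy–Schwarz, dropping the indicator changes the means by $\preceq\Pr[\text{illegal}]^{1/2}\le\varepsilon$.
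- The resulting mean (5) and its gradient differ from those of $\mathcal K$ by $\preceq e^{-\rho^2/4}\le\varepsilon$.

By (4), it follows that

$$\omega_c\le\mathbf E|\bar Z_c(g)|+\sum_{j\in M}B(f_j-c)|v_j|+\sum_lB(c_l-c)\,a_l .$$

Here $B(\xi)\preceq\varepsilon$ for $|\xi|<\Delta/3$, and $B(\xi)\preceq b^{-m}+(\sqrt m/|\xi|)^m$ otherwise. Let $c$ range over an admissible $P$. By Lemma 2.1, both coefficient matrices have row and column sums $\preceq\varepsilon$. Their $\ell_1$ and $\ell_2$ operator norms are therefore $\preceq\varepsilon$.

*The noise.* The constant $1$ and the coordinates of $t$ are orthonormal random variables. Bessel's inequality gives $|\mathbf EZ_c(g)|^2\le Q_c^0(g)$. The variance of $\bar Z_c(g)$ is at most $\varepsilon^2(1+T^2)Q_c^0(g)\le Q^0_c(g)$. By Lemma 5.3, $\sum_{c\in P}\mathbf E|\bar Z_c(g)|^2\lesssim\mu^2$.

We conclude that $\|\omega_P\|_p$ satisfies the bound of the lemma for each admissible $P$.

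*The maximum over $P$.* Step 3 is the usual median of means for vectors [NY83]. If more than half of the $r$ vectors are within $y$ of $Y_c^*$, the chosen ball has radius at most $2y$ and contains one of them, so $E_c\le3y$. By Markov's inequality and a union bound, $\Pr[E_c>3y\omega_c]\le(4/y)^{r/2}$. Integrating over $y\ge16$ gives

$$\mathbf E(E_c-48\omega_c)_+^2\lesssim2^{-r}\omega_c^2 .$$

Hence $\mathbf E\,\mathcal E_p\lesssim\max_P\|\omega_P\|_p+2^{-r/2}\|\omega_L\|_p$.

The list $L$ is $1/(2\Gamma)$-separated, so a ball of radius $\Delta$ contains at most $(1+4\Gamma\Delta)^d$ of its points. Color $L$ greedily so that each class is $\Delta$-separated, and split the classes larger than $k$. This partitions $L$ into at most $q$ admissible sets. Since $2^{-r/2}q\le1$, the second term is at most the first. ∎

**Lemma 7.2.** *The output of Reestimate is a model with $D_p'\lesssim\mathcal E_p$ and $M_p'\le U_p+O(\mathcal E_p)$.*

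*Proof.* We first establish two facts about step 4.

**(a)** *A tone proposed at $c$ has distortion $\lesssim E_c$.*

Write $Y_c^*=y^*(1,\xi)$. If $y^*\ne0$, then $\xi=f_j-c$ and $y^*=v_j\vartheta(\xi)\kappa(\xi)$ for some $j$. Since $|\xi'|\le2$, the proposed amplitude $w$ satisfies $|w|\lesssim|Y^0|$.

Suppose $|Y^0|\le10E_c$. Then $|w|\lesssim E_c$. If the tone matches some $j$, then $|f_j-c|\le5/2$, so also $|v_j|\lesssim|y^*|\le11E_c$. In either case the distortion is $\lesssim E_c$.

Suppose instead that $|Y^0|>10E_c$. Then $|y^*|\ge0.9|Y^0|$ and $|y^*||\xi|\le|Y^1|+E_c\le2.1|Y^0|$, so $|\xi|\le3$. Consequently $|Y^1-Y^0\xi|\le4E_c$, and

$$|\xi'-\xi|\le4E_c/|Y^0|<1/2.$$

So the tone matches $j$. We have $v_j=y^*/\kappa(\xi)$, so $|v_j|\lesssim|Y^0|$ and $|v_j||\xi'-\xi|\lesssim E_c$. On the ball of radius $3$, the function $1/\kappa$ is bounded and Lipschitz with absolute constants. Thus $|w-v_j|\lesssim E_c+|y^*||\xi'-\xi|\lesssim E_c$.

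**(b)** *If $|c-f_j|\le1$ and $|v_j|>CE_c$ for a large constant $C$, then $c$ proposes a tone that matches $j$ and has magnitude at least $|v_j|/2$.*

Here $|y^*|\ge|v_j|/3$ and $|\xi|\le1$. So $|Y^1|\le|y^*|+E_c\le2|Y^0|$ and $|Y^0|>10E_c$, and the second case of (a) applies.

Now consider step 5. The output frequencies are $2\Delta$-separated, and each is within $2$ of its candidate. These candidates form an admissible set, so (a) gives $D_p'\lesssim\mathcal E_p$.

Every true tone $j$ that is not counted in $U_p$ has a point of the input list within $1/2$. After step 1 it has a candidate $c(j)$ within distance $1$. These candidates form an admissible set, so the tones with $|v_j|\le CE_{c(j)}$ have $\ell_p$ norm $\lesssim\mathcal E_p$.

Take any other such $j$ that the output misses. By (b), it had a matching proposal of magnitude at least $|v_j|/2$. That proposal was lost for one of two reasons.

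- *An earlier output tone lies within $2\Gamma\Delta\le\eta/5$ of it.* That tone does not match $j$, and it is too far from the other true frequencies to match them. Its distortion is therefore its magnitude, which is at least $|v_j|/2$. Different $j$ give different tones.
- *There are $k$ earlier output tones.* All have magnitude at least $|v_j|/2$. Since $|S|\le k$, the number of unmatched output tones is at least the number of missed true tones. So we can assign a distinct unmatched output tone to each such $j$.

In each case the tones concerned have $\ell_p$ norm at most $2D_p'$. ∎

### 7.2 Analysis of the main loop

**Proof of Theorem 3.4.** The assumption on $T$ gives $\eta\ge10\Gamma\Delta$ after rescaling. Condition on the event of Theorem 3.1. The other samples used in a round are independent of the model at the start of that round, so Lemmas 3.2 and 3.3 apply conditionally on the past.

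*Reducing the $\ell_1$ error.* Let $P_p=M_p+\varepsilon^{-1/2}D_p$, and let primes denote values after round $i$. For large $C_1$, Theorem 3.1 and Lemmas 3.2 and 3.3 give

$$\mathbf EP_1'\le P_1/16+\varepsilon\sqrt{k/I}\,P_2+\varepsilon^{-1}\sqrt k\,\mu,$$

$$\mathbf EP_2'\le P_2/16+O(P_1/\sqrt{k_i})+\varepsilon^{-1}\mu.\tag{9}$$

Let $\Phi=P_1+\sqrt{\varepsilon k/I}\,P_2$. Since $k_i\ge k/I$,

$$\mathbf E\Phi'\le\big(1/16+O(\sqrt\varepsilon)\big)\Phi+2\varepsilon^{-1}\sqrt k\mu\le\Phi/8+2\varepsilon^{-1}\sqrt k\mu .$$

Initially $\Phi\le2\sqrt k\|v\|_2\le2\sqrt k\mu/\delta$. So at the start of every round $i\ge I/2$ we have $\mathbf E\Phi\le4\varepsilon^{-1}\sqrt k\mu$. In particular,

$$\mathbf EP_1\le4\varepsilon^{-1}\sqrt k\,\mu,\qquad\mathbf EP_2\le4\varepsilon^{-3/2}\sqrt I\,\mu .$$

*From $\ell_1$ to $\ell_2$.* Apply (9) for $I/2\le i<I$, using $k_i\ge k2^{i-I}$. At the start of round $I$,

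$$\mathbf EP_2\lesssim16^{-I/2}\varepsilon^{-3/2}\sqrt I\mu+\varepsilon^{-1}\mu\sum_{i<I}16^{-(I-1-i)}2^{(I-i)/2}\lesssim\varepsilon^{-3/2}\mu .$$

*Removing the dependence on $\varepsilon$.* The last twelve rounds have $k_i=k$. Let $X_i$ and $X_i^D$ be the expectations of $M_2+D_2$ and of $D_2$ after $i$ rounds. For $i\ge I$, Lemmas 3.2 and 3.3 give

$$X^D_{i+1}\lesssim\lambda\varepsilon X_i+\mu,\qquad X_{i+1}\lesssim\lambda\sqrt\varepsilon X_i+X_i^D+\mu .$$

Hence $X_{i+2}\le\varepsilon^{1/4}X_i+O(\mu)$. Six applications yield $X_{I+12}\lesssim\mu$. By Markov's inequality and Lemma 2.3, (6) holds with conditional probability at least $0.95$.

*Sample complexity and runtime.* All sample points are chosen without looking at the signal. One shift at capacity $k'$ uses at most $(2b)^m=2^{O(m)}k'$ samples. There are three sources of samples.

- The stored hashings use $2^{O(m)}k\cdot r_{\max}\cdot n\log2F'$.
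- The fresh hashings use $2^{O(m)}k\cdot n\log2F'$, because $\sum_ik_i\le14k$.
- The calls to Reestimate use $2^{O(m)}k\cdot rI$.

Here $I$ and $\log2F'$ are $O(\Lambda)$, both $n$ and $r_{\max}$ are at most $2^{O(m)}\log\Lambda$, and $r\le2^{O(m)}\log(2\Gamma\Lambda)$. This gives the sample bound.

In each round, every shift costs one FFT and at most two of the transforms in Lemma 9.2. Every bucket and scale costs one linear program of size $\mathrm{poly}(n)$. Lemma 9.1 handles Thin, and also finds the nonzero term, if any, of $\sum_lw_l\mathcal K(c_l-c)$. Summing these costs gives the stated runtime in expectation.

We stop the algorithm at $100$ times this bound. The stopping rule, the neighbor searches and Theorem 3.1 each add at most $0.01$ to the failure probability. ∎

### 7.3 Choosing the rank

**Proof of Corollary 3.5.** Take $m=2d$, so that $\Gamma=1$, and use the ball inscribed in $Q$. On $Q$, the Gaussian densities that define $\|\cdot\|_\sigma$ are within factors depending only on $d$ of the uniform density. So (6) gives the error bound. Packing gives $k\le(1+2F/\eta)^d$ without loss of generality, so $\log k=O(\Lambda)$. ∎

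**Proof of Corollary 3.6.** For $y\ge0$ we have $(1+y/m)^m\le(2/\gamma)^me^{\gamma y/2}$. The overhead in the runtime is therefore at most $(C/\gamma)^m(k/\delta)^{\gamma/2}$ for an absolute constant $C\ge2$. Take

$$\gamma_0=\frac{\gamma}{2\log_2(C/\gamma)},\qquad m=\min\{2d,\lceil\gamma_0\log_2k+\log_22d\rceil\}.$$

Then $(C/\gamma)^m\le k^{\gamma/2}\mathrm{poly}(d)$ and $\Gamma\le2^{1/\gamma_0}$. This proves the first statement.

Now let $Q$ have side $4dT$. Let $Q^-$ and $Q^+$ be the concentric cubes of sides $(4d-2)T$ and $(4d+2)T$. Their volumes are within a factor $2$ of that of $Q$. Run the algorithm on the ball of radius $T$ around a uniformly random $t_0\in Q^-$.

For each fixed $s$, the expected Gaussian mean square of the noise on this ball is at most $2\|g\|_Q^2$. For $s\le s'\le s+1/d$, the Gaussian density with parameter $s$ is at most $\sqrt e$ times the one with parameter $s'$. So the supremum over $s$ is controlled by $d+1$ values. With probability $0.9$, the algorithm therefore sees noise of norm $O(\sqrt d)\|g\|_Q$.

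Moving the origin from $t_0$ to any $t_1\in Q^+$ multiplies each distortion by at most $1+|t_1-t_0|/\sigma=O(d^2)$. By Lemma 2.3, the Gaussian norm of $x^*-\chi$ around $t_1$ is $O(d^{5/2})(\|g\|_Q+\delta\|v\|_2)$. Averaging the densities $N(t_1,\sigma^2I)$ over $t_1\in Q^+$ gives a density that is at least a constant times the uniform density on $Q$. The bound on $\|x^*-\chi\|_Q$ follows. ∎

## 8 A lower bound on the duration

The proof uses a signal with many vanishing moments, in the spirit of [Moi15, RV17, CM21], and hides it in a random subspace.

**Proof of Theorem 3.7.** In this proof, let $n=\min\{d,\lfloor\log_4k\rfloor\}$. A maximal $\eta$-separated subset of the ball of radius $4\eta$ in $\mathbb R^n$ has at least $4^n$ points, by comparing volumes. Let the $f_j$ be $4^n$ of them.

The polynomials of degree less than $n$ on $\mathbb R^n$ form a space of dimension $\binom{2n-1}n<4^n$. So there is a unit vector $v$ with $\sum_jv_jP(f_j)=0$ for every such polynomial $P$. Embed $\mathbb R^n$ in $\mathbb R^d$ by a uniformly random linear isometry, and let $\Pi$ be the projection onto its image. Taylor's theorem gives

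$$|x^*(t)|\le\|v\|_1\frac{(4\eta|\Pi t|)^n}{n!}\le\Big(\frac{8e\eta|\Pi t|}n\Big)^n .$$

For $a\ge3$, let $B=\{t:|t|\le T,\ |\Pi t|\le aT\sqrt{n/d}\}$. If $n=d$, this is the whole ball. Otherwise a fixed point of the ball lies outside $B$ with probability at most $\exp(n(1-a^2+2\ln a)/2)\le e^{-a^2n/4}$ [DG03]. In that case $n=\lfloor\log_4k\rfloor$, so a suitable $a=a(C)$ makes the probability at most $k^{-C}/2$.

For small $c$ we have $|x^*|\le(O(ac))^n\le1/(4C)$ on $B$. Set $g=-x^*$ on $B$ and $g=0$ elsewhere.

On the zero signal with zero noise, the algorithm must output only zero amplitudes with probability $9/10$. Fix its coins and consider its queries on that input. With probability at least $1/2$ over the embedding they all lie in $B$, and the algorithm then behaves identically on $x^*+g$. So for some embedding it outputs only zero amplitudes with probability at least $2/5$. Such an output has $\mathrm{Err}\ge1$, while the allowed error is at most $3/4$. ∎

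## 9 Utilities

### 9.1 Neighbor search

**Lemma 9.1.** *Fix a list of $N$ points, a radius $R$, and $p_0\in(0,1/2)$. Suppose points of the list are inserted and queried, each $O(1)$ times, and the inserted set stays $R$-separated. There is a data structure whose queries return either nothing or an inserted point within $\Gamma R$. With probability at least $1-p_0$, it returns a point whenever an inserted point within $R$ exists. The expected total time is $2^{O(m)}(N+N^2/k)\log^{O(1)}(N/p_0)$.*

*Proof.* If $m=2d$, use a grid of side $R/\sqrt d$. Each cell holds at most one inserted point. By comparing volumes, a ball of radius $R$ meets $2^{O(d)}$ cells.

Otherwise use the hash functions of [DIIM04]. Map the points to $\mathbb R^m$ by a standard Gaussian matrix, and round them to a randomly shifted grid of side $2R$. Points within distance $R$ collide with probability at least $2^{-m}$. Points farther apart than $\Gamma R$ collide with probability at most $(2/\Gamma)^m=2^m/k$.

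With $O(2^m\log(N/p_0))$ independent tables, every pair of list points within distance $R$ collides in some table, with probability at least $1-p_0$. A query scans its cells and stops at the first point within $\Gamma R$. The extra work is bounded by the number of collisions between far pairs. ∎

Thin queries each point in turn, and inserts it if nothing is returned. For step 2 of Reestimate, we insert the frequencies of $\chi$ and query the candidates with $R=\rho+1$. Since $\Gamma(\rho+1)<\Delta/2$, at most one frequency can be returned, and no other contributes to the sum.

We take $p_0=1/(300(I+12))$, so all searches succeed with probability at least $0.99$. In Section 7.2, define all error quantities to be zero from the first failed search onward. The recurrences then hold without conditioning on success.

### 9.2 Semi-equispaced Fourier transform

We use the Taylor expansion method of [AD96], truncated by total degree.

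**Lemma 9.2.** *Let $\theta_1,\dots,\theta_N$ be points of the torus and $\delta'\in(0,1)$. Let $u$ range over the support of $G$. The matrix $(e^{\mathbf i\langle\theta_l,u\rangle})_{u,l}$, or its transpose, can be applied to a vector $w$ with error at most $\delta'\|w\|_1$ per entry, in time $2^{O(m)}(1+\ln(1/\delta')/m)^m(N+b^m\log b)$.*

*Proof.* Write $\theta_l=\beta_l+\psi_l$, where $\beta_l$ is the nearest bucket. Then $|\langle\psi_l,u\rangle|\le m$. Replacing $e^{\mathbf i\langle\psi_l,u\rangle}$ by its Taylor polynomial of degree $D=O(m+\ln(1/\delta'))$ changes each entry by at most $\delta'$.

The polynomial has $\binom{D+m}m\le(e(1+D/m))^m$ monomials, each a function of $u$ times a function of $l$. Each monomial is handled by two diagonal scalings and one FFT on the bucket grid. ∎

The lemma evaluates $\chi$ at all points $t+Au$. Its transpose evaluates $W_{A^{\mathsf T}c}$ at all candidates $c$.

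We also need $\kappa(\xi)$ for $|\xi|\le\rho+1$. The function $e^{|\xi|^2}\kappa(\xi)$ is a power series in $|\xi|^2$, with constant term $1$ and $i$-th coefficient in $[0,1/i!]$. We precompute $O(\rho^2+\ln(1/\delta'))$ coefficients, which gives relative error at most $\delta'$.

**Effect of the errors.** Take $\delta'=\varepsilon\delta/k^2$, and put $\tau=\varepsilon(\mu+D_2)/k$. The amplitudes of a model satisfy $\|w\|_1\le\sqrt k(\|v\|_2+D_2)$, so $\delta'\|w\|_1\le\tau$. The proofs change as follows.

- Every bucket value in Locate has error at most $\tau$. In Section 6.1 this adds $\tau$ to each $\mu_j$.
- In Section 6.2 it adds $O(\tau^2)/K(\theta_j-\beta)^2$ to $X_j$, after at most doubling $X_j$. The expectation of the added term is at most $O(\tau^2)4^m/\Omega\preceq\tau^2$.
- In step 2 of Reestimate, the input to the transposed transform has expected $\ell_1$ norm $\lesssim\|v\|_1+\|w\|_1+\|g\|$. Together with the errors in $\chi$ and $\kappa$, this adds $\preceq\tau$ to each $\omega_c$. The $r$ repetitions remain independent.
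- In step 4, the error in $\kappa$ changes a proposed amplitude by $\lesssim\delta'(\|v\|_2+E_c)$. So Lemma 7.2 holds with $E_c+\tau$ in place of $E_c$.

Each of these bounds is summed over at most $k$ indices, and $k\tau=\varepsilon(\mu+D_2)\le\varepsilon(\mu+D_1)$. The added terms are therefore absorbed by those already present in Theorem 3.1 and Lemmas 3.2 and 3.3. Since $\ln(1/\delta')=O(m+\ln(k/\delta))$, the runtime is as claimed.

## A Omitted proofs

**Proof of Lemma 2.1.** The first statement is the triangle inequality. By comparing volumes, a ball of radius $R\ge\Delta/3$ contains at most $(1+2R/\Delta)^d\le(5R/\Delta)^d$ points of $P$. This gives the bound $R_i$. Finally,

$$\sum_{i\le k}(\sqrt m/R_i)^m=5^m\varepsilon\,\Gamma^{-m}\sum_{i\le k}i^{-m/d}.$$

The last sum is at most $2$ if $m=2d$, and at most $k=\Gamma^m$ otherwise. ∎

**Proof of Lemma 2.2.** We have $K(\theta)=\prod_iD(\theta_i)^2$, where $D(y)=\frac{\sin(by/2)}{b\sin(y/2)}$. This function satisfies $|D|\le1$, and $D(y)^2\ge1/2$ for $|y|\le\pi/(4b)$. Summing $K$ over the buckets leaves $(4b)^mG(0)=4^m$. This proves part 1.

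On $[-\pi,\pi]$ we have $|D(y)|\lesssim(1+b|y|)^{-1}$ and $|D'(y)|\lesssim b(1+b|y|)^{-1}$, which gives part 2.

For part 3, moving a coordinate by $\pi/b$ changes $1+b|\theta_i|$ by a factor of at most $1+\pi$. We may therefore replace each $\theta_j$ by its bucket. The sum over all buckets factors into $m$ one-dimensional sums, each $\lesssim\sum_{z\in\mathbb Z}(1+|z|)^{-3/2}$.

For part 4, the coordinates of $A^{\mathsf T}\xi$ are independent $N(0,\alpha^2|\xi|^2)$ variables. Modulo $2\pi$, each has density at most $\frac1{2\pi}+\frac1{\sqrt{2\pi}\,\alpha|\xi|}$. Since $\int(1+b|y|)^{-2}dy\le2/b$, the expectation is at most $(1/b+\sqrt m/|\xi|)^m$. ∎

**Proof of Lemma 2.3.** Under $N(0,sI)$, the inner product of $e_f$ and $e_{f'}$ is $e^{-s|\xi|^2/2}$, where $\xi=f-f'$. This function and its derivatives of order at most two are $\preceq e^{-|\xi|^2/4}\preceq(\sqrt m/|\xi|)^m$. By Lemma 2.1, the off-diagonal part of the Gram matrix of the $e_{f_j}$ has row sums $\preceq\varepsilon$. This gives the first statement.

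Applying (4) in each argument gives $|\langle y_l,y_{l'}\rangle|\preceq a_la_{l'}(\sqrt m/|c_l-c_{l'}|)^m$ for $l\ne l'$. Also $\|y_l\|\le\sqrt2\,a_l$, because $|e_f(t)-e_c(t)|\le|\langle f-c,t\rangle|$. The Schur test and Lemma 2.1 give $\|\sum_ly_l\|^2\le(2+\lambda\varepsilon)D_2^2$. ∎

**Proof of Claim 5.1.** Fix a scale. With probability $1-e^{-\Omega(n)}$, the matrix with rows $z_i$ has norm at most $2\sqrt n$.

For a fixed unit vector $y$, the sum $\sum_i|\langle y,z_i\rangle|$ has mean $n\sqrt{2/\pi}$ and is a $\sqrt n$-Lipschitz function of the $z_i$. So it is at least $0.7n$ with probability $1-e^{-\Omega(n)}$. Take a union bound over a $0.1$-net of the sphere of size at most $21^d$. Passing from the net to the sphere loses at most $0.2n$, so the scale is balanced.

The pairs are independent, and each has a shift in $E$ with probability at most $2^{-11}$. By the Chernoff bound, more than $n/512$ pairs do so with probability $e^{-\Omega(n)}$. The choice of $n$ allows a union bound over all $\log_22F'$ scales. ∎
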